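\documentclass[10pt]{amsart}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\dbJ}{\bar{\partial}_J}
\newcommand{\End}{\mathrm{End}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\frso}{\mathfrak{so}}
\renewcommand{\ge}{\geqslant}
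\renewcommand{\le}{\leqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Splitting principle and infinitesimal invariants]{Splitting principle and infinitesimal invariants of cycles on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cX\to B$ be a smooth projective family of hyperk\"ahler manifolds over a smooth affine base.
We prove that the K\"unneth projectors of the fibres have a unique multiplicative lift to the Hodge cohomology of $\cX\times_B\cX$.
This establishes Beauville's splitting principle in Hodge cohomology, for every deformation type and every Picard number.
It follows that all Mumford-Griffiths invariants of the relations predicted by the Beauville-Voisin conjecture vanish,
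on any projective hyperk\"ahler manifold and on its powers.
We obtain a similar result for the Chern classes of hyperholomorphic bundles.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about infinitesimal invariants of algebraic cycles on projective hyperk\"ahler manifolds.
A compact K\"ahler manifold will be called hyperk\"ahler if it is simply connected and its holomorphic two-forms
are the multiples of one symplectic form. Conjectures of Beauville \cite{Be} and Voisin \cite{Vo1} predict
many relations in the Chow ring of such a manifold. We show that these relations hold in the cohomology
of absolute K\"ahler differentials. Chow groups are taken with rational coefficients.

\subsection{The splitting principle and Hodge cohomology}
According to Beauville's splitting principle \cite{Be}, the conjectural Bloch-Beilinson filtration on the Chow ring
of a hyperk\"ahler manifold $X$ should come from a grading of this ring. In the formulation of Shen and Vial \cite{SV},
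the K\"unneth projectors of $X$ should lift to projectors in $\CH(X\times X)$ that are compatible with the intersection product.
Such lifts have been found for K3 surfaces \cite{BV}, their Hilbert schemes \cite{Vi}, generalized Kummer varieties \cite{FTV}
and varieties of lines on cubic fourfolds \cite{SV}, \cite{FLV}. In each case the proof uses an explicit construction of $X$.

To test the principle, one puts $X$ in a family $f\colon\cX\to B$ and passes to the cohomology of the total space,
where the Leray filtration replaces that of Bloch and Beilinson. For K3 surfaces, Voisin \cite{Vo2} proved that
$Rf_*\bbQ$ decomposes multiplicatively over a dense open subset of $B$, and she showed that this fails for simple
families of other varieties. For hyperk\"ahler families, Bergeron and Li \cite{BL} used automorphic methods
to control the classes of cycles whose codimension is small compared to $b_2(X)$.
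The analogous question for Lagrangian fibrations is the subject of \cite{DQ}.

We work with the Hodge cohomology of the total space. Let $k$ be a subfield of $\bbC$, let $B$ be a smooth affine $k$-variety and let
\begin{equation}\label{eqn_f}
f\colon \cX\to B
\end{equation}
be a smooth projective morphism of relative dimension $d$. We write $\cX^m$ for the $m$-th fibre power over $B$ and set
$$
A^{p,q}(\cX)=H^q(\cX,\Omega^p_{\cX/k}),\qquad A(\cX)=\oplus_{p,q}A^{p,q}(\cX).
$$
The ring $A(\cX)$ has a Leray filtration $F^\bullet$ and receives a cycle class map $\cl\colon \CH^p(\cX)\to A^{p,p}(\cX)$.
If $\cl(z)\in F^s$, the image of $\cl(z)$ in $\gr^s_F$ is called the $s$-th Mumford-Griffiths invariant of $z$, see \cite{EP}, \cite{LS}.
For $s=0$ it is the cohomology class of $z$ on the fibres. The higher invariants generalize the differential forms of Mumford \cite{Mu}
and the infinitesimal invariant of a normal function. They are one of the main tools for proving that a homologically trivial
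cycle is not rationally trivial. For example, they show that the relation $K_C\times K_C=(2g-2)\Delta_*K_C$ fails
on the square of a very general curve of genus $g\ge4$, see \cite{GG}.

We call (\ref{eqn_f}) a family of hyperk\"ahler manifolds if its fibres over complex points are hyperk\"ahler.
Let $\Delta\in A^{d,d}(\cX^2)$ be the class of the relative diagonal. Let $\delta\in A^{2d,2d}(\cX^3)$ be the class of the small diagonal,
viewed as a correspondence from $\cX^2$ to $\cX$. Here is the main result.

\begin{thm}\label{thm_main}
Let $f\colon\cX\to B$ be a smooth projective family of hyperk\"ahler manifolds over a smooth affine variety.
There exists a unique decomposition $\Delta=\pi_0+\ldots+\pi_{2d}$ into orthogonal idempotent correspondences
$\pi_i\in A^{d,d}(\cX^2)$ that restrict to the K\"unneth projectors of the fibres and satisfy
\begin{equation}\label{eqn_mult}
\pi_l\circ\delta\circ(\pi_i\otimes\pi_j)=0\quad\mbox{for } l\neq i+j.
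\end{equation}
It induces ring gradings $A(\cX^m)=\oplus_{s\ge0}A(\cX^m)_{(s)}$ that split the Leray filtrations and are preserved by
pull-back along projections. The classes of divisors on $\cX$, the Chern classes of $T_{\cX/B}$ and the class $\Delta$ have degree zero.
\end{thm}

We prove the theorem in section \ref{sec_proof}. It puts no restriction on the deformation type, the second Betti number
or the codimension, and the base does not have to be shrunk.

We stress that this is a statement about Hodge cohomology. We do not prove the splitting principle in the Chow ring,
nor the multiplicative decomposition of $Rf_*\bbQ$. The theorem shows that Mumford-Griffiths invariants give no obstruction to either.

The proof rests on a formality argument. Along a fibre $X$, the cohomology of $\Omega^\bullet_\cX$ is computed by the Dolbeault algebra of $X$,
with the differential twisted by contraction with the Kodaira-Spencer forms. A hyperk\"ahler metric provides a second differential $\dbJ$
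on this algebra, studied by Verbitsky \cite{Ve1}, \cite{Ve3}. The method of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}
has been applied to the pair $(\db,\dbJ)$ before: see \cite{MO} for endomorphisms of hyperholomorphic bundles and \cite{GT} for hypercomplex manifolds.
A stronger form of formality for a single hyperk\"ahler manifold is proved in \cite{Co}.
What we add is the observation that $\dbJ$ commutes with contraction by harmonic Kodaira-Spencer forms,
so that formality survives the twist. This gives the projectors at every point of $B$.
They solve a system of linear equations, and the homogeneity of the period domain allows us to solve that system over all of $B$.

\subsection{The Beauville-Voisin conjecture}\label{sec_bv}
Let $X$ be a smooth complex projective variety. Its arithmetic Hodge cohomology is the ring
$$
A(X/\bbQ)=\oplus_{p,q}H^q(X,\Omega^p_{X/\bbQ}).
$$
It is the direct limit of the rings $A(\cX)$ over the models $\cX\to \mathrm{Spec}(R)$ of $X$,
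where $R\subset\bbC$ is a smooth $\bbQ$-algebra of finite type and $k=\bbQ$.
A cycle has zero class in this ring exactly when all its Mumford-Griffiths invariants vanish.
If $X$ is hyperk\"ahler, then so are its Galois conjugates, by the Beauville-Bogomolov decomposition theorem.
Hence Theorem \ref{thm_main} applies to every model, and in the limit we get a canonical grading of $A(X^m/\bbQ)$.

The Beauville-Voisin conjecture \cite{Vo1} says that the subring of $\CH(X)$ generated by divisors and Chern classes
injects into cohomology. For K3 surfaces, Voisin also conjectured a version for the powers $X^m$, with the diagonals as additional generators.
We refer to \cite{Vo1}, \cite{Fu}, \cite{MN} and \cite{Ma} for results on particular manifolds. In arithmetic Hodge cohomology
both statements hold in general.

\begin{cor}\label{cor_bv}
Let $X$ be a projective hyperk\"ahler manifold. Let $z\in\CH^p(X^m)$ be a polynomial in the pull-backs of divisors on $X$,
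of the Chern classes of $X$ and of the diagonal in $X\times X$. If $z$ is homologically trivial, then its class in
$H^p(X^m,\Omega^p_{X^m/\bbQ})$ is zero.
\end{cor}
\begin{proof}
Choose a model $\cX$ on which the divisors are defined, and extend $z$ to $\cX^m$ by the same polynomial.
By Theorem \ref{thm_main}, its class lies in $A(\cX^m)_{(0)}$. Since $z$ is homologically trivial, the class also lies in $F^1$.
These two subspaces intersect trivially.
\end{proof}

\subsection{Hyperholomorphic bundles}
Let $X$ be a product of projective hyperk\"ahler manifolds. The gradings for the factors induce a grading of $A(X/\bbQ)$.
We call a vector bundle $E$ on $X$ projectively hyperholomorphic if there exist a hyperk\"ahler metric on $X$ and a Hermitian metric on $E$
such that the curvature of $\End(E)$ is $\mathrm{SU}(2)$-invariant. By \cite{Ve1}, this is the case when $E$ is slope stable
and $c_2(\End(E))$ is $\mathrm{SU}(2)$-invariant. Relations between the Chern classes of such bundles in the Chow ring
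are important in \cite{MSY}, where some of them are deduced from the generalized Franchetta conjecture.
The next result bounds the degrees of these classes by the number of first order deformations of $E$.
We write $\End_0(E)$ for the bundle of traceless endomorphisms.

\begin{thm}\label{thm_bundles}
Let $E$ be a projectively hyperholomorphic bundle of rank $r$ on a product $X$ of projective hyperk\"ahler manifolds,
and let $e=\dim H^1(X,\End_0(E))$. Then the class of $\ch(E)\exp(-c_1(E)/r)$ lies in $\oplus_{s\le e}A(X/\bbQ)_{(s)}$.
In particular, if $e=0$, then all Chern classes of $E$ have degree zero.
\end{thm}

The proof is in section \ref{sec_proof2}. It follows that the Chern classes of bundles with $e=0$
may be added to the list of generators in Corollary \ref{cor_bv}.

\subsection{Organization of the paper}
In section \ref{sec_hodge}, we recall the formalism of Hodge cohomology and reduce Theorem \ref{thm_main} to a linear problem,
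the existence of a degree operator. Section \ref{sec_quat} collects the facts about $\dbJ$ that we need.
Section \ref{sec_fibre} contains the formality result, Proposition \ref{prop_formal}, and the computation of Chern classes,
Proposition \ref{prop_chern}. In section \ref{sec_fam}, we pass from one fibre to the family and prove both theorems.

\section{Hodge cohomology and degree operators}\label{sec_hodge}

In this section, $f\colon\cX\to B$ is as in (\ref{eqn_f}), with geometrically connected fibres.
All relative dimensions are assumed to be even, so that push-forward maps introduce no signs.

\subsection{The Leray filtration}\label{sec_leray}
Hodge cohomology of smooth varieties has cup products, pull-backs and proper push-forwards, which satisfy the projection
formula and base change and are compatible with the cycle class map, see e.g. \cite{CR}.
So we can compose correspondences over $B$ in the usual way, and $\Delta$ is the unit.
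A correspondence $\gamma\in A(\cX^2)$ acts by $\gamma_*(a)=p_{2*}(p_1^*a\cdot\gamma)$.
For a projection $p\colon\cY\times_B\cX\to\cY$, with $\cY$ smooth and projective over $B$, the push-forward is induced by the quotient map
\begin{equation}\label{eqn_push}
\Omega^{a}_{\cY\times_B\cX}\to p^*\Omega^{a-d}_\cY\otimes\Omega^d_{\cX/B}
\end{equation}
and the relative trace. The Chern character of a vector bundle $\cE$ has class $\tr\exp(\At(\cE))$, where
$\At(\cE)\in H^1(\cX,\Omega^1_\cX\otimes\End(\cE))$ is the Atiyah class, taken with the appropriate sign.

The groups $A^{p,q}(\cX)$ are finitely generated $\cO(B)$-modules. The relative Hodge cohomology groups
$H^{p,q}(\cX/B)=H^q(\cX,\Omega^p_{\cX/B})$ are projective $\cO(B)$-modules whose formation commutes with base change \cite{De}.
We call $p+q$ the fibre degree. Contraction with the Kodaira-Spencer class gives the Higgs field
$$
\theta\colon H^{p,q}(\cX/B)\to\Omega^1(B)\otimes H^{p-1,q+1}(\cX/B),
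$$
which is also the differential of the period map.

The powers of the ideal generated by $f^*\Omega^1_B$ filter the algebra $\Omega^\bullet_\cX$. The induced finite filtration $F^\bullet$
on $A(\cX)$ is the Leray filtration. Since $B$ is affine, the first page of the corresponding spectral sequence is the complex
$$
(\Omega^\bullet(B)\otimes H(\cX/B),\theta).
$$
In particular, $\gr^s_FA^{p,q}(\cX)$ is a subquotient of $\Omega^s(B)\otimes H^{p-s,q}(\cX/B)$, and $F^1$ is the kernel of
the restriction map $A(\cX)\to H(\cX/B)$. Cup products, pull-backs along projections and the maps (\ref{eqn_push}) respect
the filtrations. On the first page they induce the same operations on relative Hodge cohomology.

Let $h\in A^{1,1}(\cX)$ be the class of a relatively ample line bundle. Multiplication by $h$ acts on the spectral sequence.
As $\theta$ preserves the fibre degree, the hard Lefschetz isomorphisms between fibre degrees $d-i$ and $d+i$ pass to the second page.
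The differential $d_r$ lowers the fibre degree by $r-1$. By Deligne's argument \cite{De}, the spectral sequence therefore
degenerates at the second page, see also \cite{EP}.

\subsection{Degree operators}
Let $\deg\in H^{d,d}(\cX^2/B)$ be the correspondence that acts on $H^{p,q}(\cX/B)$ as multiplication by $p+q$.
Below, subscripts indicate pull-back from the corresponding factors.

\begin{defn}
A degree operator for $\cX$ is a class $\nu\in A^{d,d}(\cX^2)$ that restricts to $\deg$ and satisfies the Leibniz rule
$\nu\circ\delta=\delta\circ(\nu\otimes\Delta+\Delta\otimes\nu)$. Explicitly, the latter is the following equation in $A(\cX^3)$:
\begin{equation}\label{eqn_leibniz}
\Delta_{12}\,\nu_{13}=\Delta_{23}\,\nu_{13}+\Delta_{13}\,\nu_{23}.
\end{equation}
\end{defn}

Consider the $\cO(B)$-linear map
\begin{equation}\label{eqn_psi}
\Psi\colon A^{d,d}(\cX^2)\to H^{d,d}(\cX^2/B)\oplus A^{2d,2d}(\cX^3)
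\end{equation}
whose components are the restriction and the difference of the two sides of (\ref{eqn_leibniz}).
Degree operators are the solutions of $\Psi(\nu)=(\deg,0)$. The form (\ref{eqn_leibniz}) of the Leibniz rule shows
that the pull-back of a degree operator along a morphism of smooth affine varieties $B'\to B$ is again a degree operator.

\begin{prop}\label{prop_degree}
Assume that $H^{0,1}(\cX/B)=0$.
\begin{enumerate}
\item The map $\Psi$ is injective. In particular, $\cX$ has at most one degree operator.
\item The formula $\nu=\sum_i i\pi_i$ gives a bijection between degree operators and decompositions of $\Delta$ into orthogonal
idempotents that restrict to the K\"unneth projectors and satisfy (\ref{eqn_mult}).
\item Let $\nu$ be a degree operator, and let $A^{p,q}(\cX)_{(s)}$ be the eigenspace of $\nu_*$ with eigenvalue $p+q-s$.
This is a ring grading, $F^s=\oplus_{t\ge s}A(\cX)_{(t)}$, and $A^{1,1}(\cX)$ has degree zero.
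\item If $\nu$ and $\nu'$ are degree operators for $\cX$ and $\cX'$, then $\nu\otimes\Delta+\Delta\otimes\nu'$
is a degree operator for $\cX\times_B\cX'$, and pull-back along the two projections preserves the gradings.
\end{enumerate}
\end{prop}
\begin{proof}
The group $F^1A^{1,1}(\cX)$ is a quotient of $\Omega^1(B)\otimes H^{0,1}(\cX/B)$, so
\begin{equation}\label{eqn_div}
F^1A^{1,1}(\cX)=0.
\end{equation}

(1) Let $\Psi(\gamma)=0$. Then $\gamma\in F^1$, and $\gamma_*h=0$ by (\ref{eqn_div}).
We multiply equation (\ref{eqn_leibniz}) for $\gamma$ by $h_1$ and push forward to the last two factors. After renumbering these factors, we get
$$
(h_1-h_2)\cdot\gamma=\Delta\cdot p_2^*(\gamma_*h)=0 .
$$
The class $h_1-h_2$ has the hard Lefschetz property on $H(\cX^2/B)$: both $h$ and $-h$ extend to $\mathfrak{sl}_2$-triples
acting on $H(\cX/B)$, and we can take their tensor product. This property passes to the second page of the spectral sequence,
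which is $\gr_FA(\cX^2)$. So multiplication by $h_1-h_2$ is injective on the part of $\gr_FA(\cX^2)$ of fibre degree less than $2d$.
If $\gamma\in F^s$ with $s\ge1$, its image in $\gr^s_F$ has fibre degree $2d-s$, and hence $\gamma\in F^{s+1}$.
The filtration is finite, so $\gamma=0$.

(2) Given the idempotents, $\sum i\pi_i$ is a degree operator by (\ref{eqn_mult}), and the $\pi_i$ are its spectral projectors.
Conversely, let $\nu$ be a degree operator. The composition $\prod_{i=0}^{2d}(\nu-i\Delta)$ lies in $F^1$, so it is nilpotent.
Thus the algebra generated by $\nu$ contains orthogonal idempotents $\pi_i$ with sum $\Delta$ such that $(\nu-i\Delta)\circ\pi_i$ is nilpotent.
They restrict to the K\"unneth projectors. Write $\nu=\sum i\pi_i+n$, where $n$ is nilpotent and commutes with the $\pi_i$.
For $\gamma=\pi_l\circ\delta\circ(\pi_i\otimes\pi_j)$, the Leibniz rule gives
$$
(l-i-j)\gamma=\gamma\circ(n\otimes\Delta)+\gamma\circ(\Delta\otimes n)-n\circ\gamma .
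$$
The right-hand side is obtained by applying to $\gamma$ a sum of three commuting nilpotent operators. This proves (\ref{eqn_mult}).
Then $\sum i\pi_i$ is a degree operator, and it equals $\nu$ by (1).

(3) By (2), the map $\nu_*$ is a semisimple derivation of $A(\cX)$. It preserves the Leray filtration and acts on
$\gr_F^sA^{p,q}(\cX)$ through $\deg$, that is, as multiplication by $p+q-s$. The last claim follows from (\ref{eqn_div}).

(4) The small diagonal of a product is the product of the small diagonals, which gives the first claim.
The second holds because the derivations $\nu_*$ and $\nu'_*$ annihilate the unit.
\end{proof}

\section{Hyperk\"ahler metrics and the quaternionic Dolbeault complex}\label{sec_quat}

In this section, we recall some results of \cite{Ve1} and \cite{Ve3}.
Let $(X,I)$ be a compact complex manifold with a hyperk\"ahler metric, that is, a metric which is K\"ahler
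for three complex structures $I$, $J$ and $IJ=-JI$. By Yau's theorem, hyperk\"ahler manifolds and their products carry such metrics.
Types of forms always refer to $I$, and $T=T^{1,0}$ denotes the holomorphic tangent bundle.
The endomorphism $J$ gives a parallel isomorphism $T^{0,1}\to T^{1,0}$.

\subsection{The second differential}
A Hermitian holomorphic vector bundle $V$ on $X$ is called hyperholomorphic if the curvature of its Chern connection
is invariant under the group $\mathrm{SU}(2)$ of unit quaternions acting on two-forms.
The bundle $T$ is hyperholomorphic, and this class of bundles is closed under tensor operations.
We denote by $\cA^{0,q}(V)$ the space of smooth $(0,q)$-forms with values in $V$, and by $\nabla$ all connections
induced by the Chern and Levi-Civita connections. Let $\bar e_a$ be a local frame of $T^{0,1}$ with dual frame $\bar e^a$.
On $\cA^{0,\bullet}(V)$ we have the two operators
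\begin{equation}\label{eqn_dbj}
\db=\sum_a\bar e^a\wedge\nabla_{\bar e_a},\qquad \dbJ=\sum_a\bar e^a\wedge\nabla_{J\bar e_a}.
\end{equation}
Both satisfy the Leibniz rule for the product defined by any parallel bilinear map $V\otimes V'\to V''$.
For $V=\Omega^p_X$ we identify $\cA^{0,q}(V)$ with the space $\cA^{p,q}(X)$ of $(p,q)$-forms. Then
\begin{equation}\label{eqn_conj}
\dbJ=\pm J^{-1}\partial J,
\end{equation}
where $J$ acts on forms as an algebra automorphism.

\begin{thm}[{\cite[section 4]{Ve1}, \cite[sections 3.2--3.4]{Ve3}}]\label{thm_verb}
For a hyperholomorphic bundle $V$ the following identities hold on $\cA^{0,\bullet}(V)$:
$$
\dbJ^2=0,\qquad \db\dbJ+\dbJ\db=0,\qquad \db^*\dbJ+\dbJ\db^*=0,\qquad \db\db^*+\db^*\db=\dbJ\dbJ^*+\dbJ^*\dbJ .
$$
\end{thm}

The third identity follows from the Kodaira relation of loc. cit., which expresses $\dbJ$ as the commutator of $\db^*$
with multiplication by the antiholomorphic symplectic form.

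\subsection{The subcomplex of closed forms}
Let $\cZ(V)\subset\cA^{0,\bullet}(V)$ be the kernel of $\dbJ$, and let $\cH(V)\simeq H^\bullet(X,V)$ be the space of harmonic forms.
We denote by $\rho\colon\cZ(V)\to H^\bullet(X,V)$ the harmonic projection. The next lemma is the argument of \cite{DGMS}
for the pair $(\db,\dbJ)$, cf. \cite{MO}. It is important for us that it applies to all pairings at once.

\begin{lem}\label{lem_dgms}
Let $V$, $V'$, $V''$ be hyperholomorphic bundles.
\begin{enumerate}
\item We have $\cZ(V)=\cH(V)\oplus\im(\dbJ)$, and the maps
$$
(\cA^{0,\bullet}(V),\db)\hookleftarrow(\cZ(V),\db)\stackrel{\rho}{\longrightarrow}(H^\bullet(X,V),0)
$$
are quasi-isomorphisms of complexes.
\item For any parallel bilinear map $V\otimes V'\to V''$ and any $\alpha\in\cZ(V)$, $\beta\in\cZ(V')$,
we have $\alpha\beta\in\cZ(V'')$ and $\rho(\alpha\beta)=\rho(\alpha)\rho(\beta)$.
\end{enumerate}
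\end{lem}
\begin{proof}
(1) The two Laplacians agree, so the decomposition is given by Hodge theory for $\dbJ$. Let $G$ be the common Green operator.
By Theorem \ref{thm_verb}, the operators $\db$ and $\db^*G$ preserve $\im(\dbJ)$. Their anticommutator is the identity on this subspace,
because it is orthogonal to $\cH(V)$. So $\im(\dbJ)=\ker(\rho)$ is an acyclic subcomplex, and the claim follows.

(2) By the Leibniz rule, $\alpha\beta$ is $\dbJ$-closed, and it is $\dbJ$-exact if one of the factors is.
So we may assume that $\alpha$ and $\beta$ are harmonic. Then $\alpha\beta$ is $\db$-closed, and its harmonic part represents the cup product.
\end{proof}

\section{Formality along a fibre}\label{sec_fibre}

\subsection{The setting}\label{sec_setting}
Let $k=\bbC$ and let $f\colon\cX\to B$ be as in section \ref{sec_hodge}. We fix a closed point $b\in B$ and assume that the fibre $X=\cX_b$
is given a hyperk\"ahler metric. The powers $X^m$ carry the product metrics.
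Let $t_i$ be local coordinates on $B$ at $b$. Their differentials $w_i$ form a basis of the cotangent space $W=T^*_bB$.
Define
$$
A_b(\cX^m)=\oplus_{p,q}H^q(X^m,\Omega^p_{\cX^m}|_{X^m}).
$$
Here the sheaves are restricted as vector bundles, so the differentials coming from the base are kept.
These rings have pull-backs along projections, and push-forwards along projections defined by (\ref{eqn_push}).
The restriction maps $A(\cX^m)\to A_b(\cX^m)$ commute with all these operations.

We will compare $A_b(\cX^m)$ with the cohomology of the fibre of the Higgs complex:
$$
K(X^m)=H\big(\Lambda^\bullet W\otimes H(X^m),\theta\big),\qquad H(X^m)=\oplus_{p,q}H^q(X^m,\Omega^p_{X^m}).
$$
We give $W$ the bidegree $(1,0)$. The differential $\theta$ raises the exterior degree in $W$ by exactly one.
So the ring $K(X^m)$ has an additional grading $\oplus_sK(X^m)_{(s)}$ by this degree, and $K(X^m)_{(0)}$ is the kernel of $\theta$ in $H(X^m)$.
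Pull-backs and push-forwards on $K(X^m)$ are induced by those on $H(X^m)$.
Permutations of the factors are counted among the projections.

\subsection{The statement and the Dolbeault model}

\begin{prop}\label{prop_formal}
In the setting \ref{sec_setting}, there exist isomorphisms of bigraded rings
$$
\Phi\colon A_b(\cX^m)\stackrel{\sim}{\longrightarrow}K(X^m),\qquad m\ge1,
$$
that commute with the natural maps to $H(X^m)$, and with pull-backs and push-forwards along projections.
\end{prop}

We first write down a complex that computes $A_b(\cX)$. Choose smooth sections $v_i$ of $T_\cX|_X$ lifting $\partial/\partial t_i$.
The forms
$$
\xi_i=\db v_i\in\cA^{0,1}(T)
$$
represent the Kodaira-Spencer classes. Adding sections of $T$ to the $v_i$, we arrange that all $\xi_i$ are harmonic.
By Lemma \ref{lem_dgms}, we then have
\begin{equation}\label{eqn_xi}
\dbJ\xi_i=0 .
\end{equation}

Evaluation on the $v_i$ and on vertical vectors identifies $\Omega^1_\cX|_X$ with $(W\otimes\cO_X)\oplus\Omega^1_X$ as a smooth bundle.
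For a section $\alpha$ of $\Omega^1_\cX|_X$ we have $(\db\alpha)(v_i)=\db(\alpha(v_i))-\alpha(\xi_i)$.
Consequently, for a holomorphic bundle $V$ on $X$ the Dolbeault complex of $\Omega^\bullet_\cX|_X\otimes V$ is identified with
\begin{equation}\label{eqn_model}
\big(\Lambda^\bullet W\otimes\cA^{0,\bullet}(\Omega^\bullet_X\otimes V),D\big),\qquad D=\db+\sum_iw_i\,\iota_{\xi_i}.
\end{equation}
Here $\iota_\xi$ is the product with $\xi$ defined by the contraction $T\otimes\Omega^p_X\to\Omega^{p-1}_X$, with the sign dictated by the
previous formula. The map that $\sum w_i\iota_{\xi_i}$ induces on $\db$-cohomology will be denoted by $\theta$.
For $V=\cO_X$ it is the Higgs field at $b$.

\subsection{Proof of Proposition \ref{prop_formal}}\label{sec_formal_proof}
Let $V$ be hyperholomorphic. The contraction is a parallel bilinear map, and $\xi_i\in\cZ(T)$ by (\ref{eqn_xi}).
By part (2) of Lemma \ref{lem_dgms}, the operators $\iota_{\xi_i}$ preserve $\cZ(\Omega^\bullet_X\otimes V)$,
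and $\rho$ carries them to the contractions with the cohomology classes of the $\xi_i$. We obtain two morphisms of complexes:
\begin{equation}\label{eqn_zigzag}
\begin{aligned}
\big(\Lambda^\bullet W\otimes\cZ(\Omega^\bullet_X\otimes V),D\big)&\hookrightarrow\big(\Lambda^\bullet W\otimes\cA^{0,\bullet}(\Omega^\bullet_X\otimes V),D\big),\\
\big(\Lambda^\bullet W\otimes\cZ(\Omega^\bullet_X\otimes V),D\big)&\stackrel{\rho}{\longrightarrow}\big(\Lambda^\bullet W\otimes H^\bullet(X,\Omega^\bullet_X\otimes V),\theta\big).
\end{aligned}
\end{equation}
They respect the finite filtration by the powers of the ideal generated by $W$. On the graded pieces they are quasi-isomorphisms,
by part (1) of the same lemma. So they are quasi-isomorphisms, and they give an isomorphism
$$
\Phi_V\colon H^\bullet(X,\Omega^\bullet_\cX|_X\otimes V)\stackrel{\sim}{\longrightarrow}H\big(\Lambda^\bullet W\otimes H^\bullet(X,\Omega^\bullet_X\otimes V),\theta\big).
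$$
By part (2) again, the $\Phi_V$ are compatible with parallel linear and bilinear maps of hyperholomorphic bundles.
For $V=\cO_X$ we get a ring isomorphism $\Phi\colon A_b(\cX)\to K(X)$. Reducing (\ref{eqn_zigzag}) modulo $W$ shows that it commutes with the maps to $H(X)$.

For $\cX^m$ we use the lifts $(v_i,\ldots,v_i)$. Their Kodaira-Spencer forms are the sums of the pull-backs of $\xi_i$ from the factors,
and they are harmonic for the product metric. So the construction applies and gives $\Phi$ for every $m$.
Let $p\colon X^m\to X^l$ be a projection. It maps the chosen lifts to the chosen lifts. Hence, in the models (\ref{eqn_model}),
the pull-back along $p$ is the usual pull-back of forms, and the push-forward (\ref{eqn_push}) is the normalized integration along the fibres,
both extended $\Lambda^\bullet W$-linearly. These two operations commute with $\partial$. They also commute with $J$,
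which acts factorwise and preserves the volume form of $X$. By (\ref{eqn_conj}), they commute with $\dbJ$.
They take harmonic forms to harmonic forms, because the harmonic forms on $X^m$ are spanned by products of harmonic forms on the factors.
Therefore they preserve the subcomplexes $\cZ$ and commute with $\rho$. This proves the proposition. \qed

\subsection{Chern classes and the diagonal}

\begin{prop}\label{prop_chern}
In the setting \ref{sec_setting}, the following statements hold.
\begin{enumerate}
\item The map $\Phi$ sends the Chern classes of $T_{\cX/B}$ to $K(X)_{(0)}$.
\item Let $\cE$ be a vector bundle of rank $r$ on $\cX$. Assume that $E=\cE|_X$ has a Hermitian metric for which $\End(E)$ is hyperholomorphic,
and let $e=\dim H^1(X,\End_0(E))$. Then $\Phi$ sends $\ch(\cE)\exp(-c_1(\cE)/r)$ to $\oplus_{s\le e}K(X)_{(s)}$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with (2). The class in question is $\tr\exp(a)$, where $a\in H^1(X,\Omega^1_\cX|_X\otimes\End_0(E))$ is the restriction
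of the traceless part of $\At(\cE)$. Composition and trace are parallel, so
\begin{equation}\label{eqn_trace}
\Phi(\tr\exp(a))=\tr\exp(\Phi_{\End(E)}(a)).
\end{equation}
The class $\Phi_{\End(E)}(a)$ is represented by a sum $a_0+a_1$ with
$$
a_0\in H^1(X,\Omega^1_X\otimes\End_0(E)),\qquad a_1\in W\otimes H^1(X,\End_0(E)).
$$
The tensor $a_1$ lies in $W'\otimes H^1(X,\End_0(E))$ for a subspace $W'\subset W$ of dimension at most $e$.
So (\ref{eqn_trace}) is represented by an element of $\Lambda^\bullet W'\otimes H(X)$, which proves (2).

For (1), let $a$ be the restriction of $\At(T_{\cX/B})$. By the same formula, it is enough to show that $\Phi_{\End(T)}(a)$
has a representative with $a_1=0$. The group $H^1(X,\End(T))$ can be non-zero, so we have to compute.

A Dolbeault representative of $a$ is obtained from any smooth rule for differentiating holomorphic sections $\sigma$ of $T_{\cX/B}$
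at the points of $X$, in all directions tangent to $\cX$. We use the Levi-Civita connection in the vertical directions
and the Lie bracket $[v_i,\sigma]$ in the direction $v_i$. The bracket is defined along $X$, because $\sigma$ is tangent to $X$, and it is vertical.
Choose local holomorphic coordinates $(z,t)$ on $\cX$, put $\partial_c=\partial/\partial z_c$, and write
$v_i=\partial/\partial t_i+\sum_cv_i^c\partial_c$, so that $\xi_i^c=\db v_i^c$.
Let $\Gamma$ be the connection matrix of our rule in the frame $\partial_c$.
On vertical vectors it is given by the Christoffel symbols $\Gamma^c_{lj}$, and $\Gamma(v_i)^c_j=-\partial_jv_i^c$.
Up to sign, $a$ is represented by $\db\Gamma$. The vertical part of this form is the curvature $R$ of $T$.
The remaining components are
$$
(\db\Gamma)(v_i)^c_j=\db(\Gamma(v_i)^c_j)-\Gamma(\xi_i)^c_j=-\partial_j\xi_i^c-\sum_l\Gamma^c_{lj}\xi_i^l=-(\nabla_{\partial_j}\xi_i)^c .
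$$
The last equality holds because the metric is K\"ahler. Define $\nabla'\xi_i\in\cA^{0,1}(\End(T))$ by
$(\nabla'\xi_i)(\bar x)(y)=(\nabla_y\xi_i)(\bar x)$ for $\bar x\in T^{0,1}$ and $y\in T^{1,0}$.
We have shown that in the model (\ref{eqn_model}) the class $a$ has a representative of the form
\begin{equation}\label{eqn_atiyah}
\pm R\pm\sum_iw_i\,\nabla'\xi_i .
\end{equation}

The metric is Ricci-flat, so the Bianchi identity and the K\"ahler identities give $\db R=\db^*R=0$. Thus $R$ is harmonic.
We claim that $\nabla'\xi_i$ is $\dbJ$-exact. Define $u_i\in\cA^{0,0}(\End(T))$ by $u_i(J\bar x)=\xi_i(\bar x)$.
Since $J$ is parallel, equation (\ref{eqn_xi}) says that
$$
(\nabla_xu_i)(y)=(\nabla_yu_i)(x)\qquad\mbox{for all }x,y\in T^{1,0}.
$$
Therefore
$$
(\dbJ u_i)(\bar x)(y)=(\nabla_{J\bar x}u_i)(y)=(\nabla_yu_i)(J\bar x)=(\nabla'\xi_i)(\bar x)(y),
$$
as claimed. So the cocycle (\ref{eqn_atiyah}) belongs to the subcomplex of $\dbJ$-closed forms, and $\rho$ maps it to the class of $\pm R$.
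This is a representative with $a_1=0$.
\end{proof}

We say that base change holds at $b$ if the maps $A(\cX^m)\otimes_{\cO(B)}\bbC\to A_b(\cX^m)$ are isomorphisms for $m\le3$.
We denote by $\Psi_b$ the fibre of the map (\ref{eqn_psi}) at $b$. Note that the correspondence $\deg$ on $X$ belongs to $K(X^2)_{(0)}$,
because $\theta$ preserves the fibre degree.

\begin{cor}\label{cor_point}
Assume that base change holds at $b$. Then $\Phi$ sends $\Delta$ to the class of the diagonal $[\Delta_X]\in K(X^2)_{(0)}$.
The element $\nu_b=\Phi^{-1}(\deg)$ satisfies
$$
\Psi_b(\nu_b)=(\deg,0),\qquad \nu_b+{}^t\nu_b=2d\,\Delta,
$$
and it acts on $A_b^{p,q}(\cX)\cap\Phi^{-1}(K(X)_{(s)})$ as multiplication by $p+q-s$.
\end{cor}
\begin{proof}
Composition of correspondences is built from cup products and from pull-backs and push-forwards along projections.
By Proposition \ref{prop_formal}, $\Phi$ respects it. The class $\Delta$ is the unit for composition in $A(\cX^2)$, hence in $A_b(\cX^2)$
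by base change. The unit in $K(X^2)$ is $[\Delta_X]$. This gives the first claim.
The two equations may now be checked in $H(X^3)$ and $H(X^2)$. There they say that the cup product and the Poincar\'e pairing of $X$ are homogeneous.
Finally, the elements of $K(X)_{(s)}$ of bidegree $(p,q)$ are represented in $\Lambda^sW\otimes H^{p-s,q}(X)$, where $\deg$ acts by $p+q-s$.
\end{proof}

\section{Families of hyperk\"ahler manifolds}\label{sec_fam}

\subsection{Locally complete families}
Let $k=\bbC$. We need some standard facts about a hyperk\"ahler manifold $X$ with an ample line bundle $L$, see \cite[section 1]{Hu}.
Let $h=c_1(L)$, and let $h^\perp\subset H^2(X,\bbR)$ be its orthogonal complement for the Beauville-Bogomolov-Fujiki form.
The deformation space of $(X,L)$ is smooth. By the local Torelli theorem, the period map identifies it with an open subset
of the period domain of $h^\perp$. The identity component $G$ of the real group $\Spin(h^\perp)$ acts transitively
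on each connected component of this domain.

By Verbitsky \cite{Ve2} and Looijenga-Lunts \cite[section 4]{LL}, the Lie algebra $\frso(H^2(X,\bbR))$ acts on $H^\bullet(X,\bbR)$ by derivations.
This action depends only on the cohomology ring. The Weil operator of $H^2$, viewed as an element of this Lie algebra,
acts on every $H^{p,q}(X)$ as multiplication by $\sqrt{-1}(p-q)$. In particular, $G$ acts on $H^\bullet(X,\bbR)$ by ring automorphisms,
and the Hodge structure on $H^\bullet$ depends $G$-equivariantly on the period point.

We call a polarized family over a smooth base locally complete if the period map for $h^\perp$ is a submersion.

\begin{lem}\label{lem_hilb}
Locally in the Zariski topology of $B$, any smooth projective family of hyperk\"ahler manifolds $\cX\to B$
is the pull-back of a locally complete family over a smooth affine variety.
\end{lem}
\begin{proof}
After shrinking $B$, we embed $\cX$ into $\bbP^N\times B$ so that each fibre $X$ is embedded by the complete linear system of a line bundle $L$.
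This gives a morphism from $B$ to the open subset $U$ of the Hilbert scheme that parametrizes hyperk\"ahler manifolds embedded by complete linear systems.
By the Kodaira vanishing theorem $H^1(X,L)=0$, so all sections of $L$ extend to any deformation of $(X,L)$.
Thus $U$ is smooth over the deformation space of $(X,L)$. It follows that $U$ is smooth and the universal family is locally complete.
It remains to cover $U$ by affine open subsets.
\end{proof}

\begin{lem}\label{lem_const}
Let $\cX\to B$ be a locally complete family of hyperk\"ahler manifolds over a smooth connected affine variety.
Then the modules $A^{p,q}(\cX^m)$ are projective, base change holds at every closed point, and the rank of $\Psi_b$ does not depend on $b$.
\end{lem}
\begin{proof}
Let $b$ and $b'$ lie in a small ball in $B(\bbC)$, over which we trivialize the cohomology.
Choose $g\in G$ taking the period point of $b$ to that of $b'$. Then $g$ is an isomorphism of bigraded rings $H(\cX_b)\to H(\cX_{b'})$.
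It fixes $h^d$, so it preserves the trace and the class of the diagonal.

The Higgs field is the differential of the period map of the total cohomology. By equivariance, at $b$ it is the composition
$$
T_bB\to\frso(h^\perp)_b^{-1,1}\to\End(H(\cX_b))
$$
of the differential of the period map for $h^\perp$ with the Lie algebra action. The first arrow is surjective by assumption.
Conjugation by $g$ identifies the second arrows at $b$ and $b'$. Lifting it to a linear isomorphism $T_bB\to T_{b'}B$,
we obtain isomorphisms of the Higgs complexes of $\cX_b^m$ and $\cX_{b'}^m$. They induce ring isomorphisms
$K(\cX_b^m)\simeq K(\cX_{b'}^m)$ that are compatible with the projections, the diagonal classes and the maps to $H(\cX_b^m)\simeq H(\cX_{b'}^m)$.

By Proposition \ref{prop_formal}, the dimension of $A_b^{p,q}(\cX^m)$ is therefore constant on $B$.
The sheaves $\Omega^p_{\cX^m}$ are flat over $B$, so Grauert's theorem gives the first two claims.
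By Corollary \ref{cor_point}, $\Phi$ identifies $\Psi_b$ with the map on $K(\cX_b^2)$ defined by the same formula.
The above isomorphisms identify these maps at $b$ and $b'$, so their ranks agree.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}\label{sec_proof}
The fibres have no holomorphic one-forms, so Proposition \ref{prop_degree} applies to $\cX$ and its fibre powers.
In view of that proposition, it remains to find a degree operator $\nu$ such that
\begin{equation}\label{eqn_extra}
\nu_*c_p(T_{\cX/B})=2p\,c_p(T_{\cX/B})\quad\mbox{for all }p,\qquad \nu+{}^t\nu=2d\,\Delta .
\end{equation}
The second equation means that $\Delta$ has degree zero, because $(\nu\otimes\Delta+\Delta\otimes\nu)_*\Delta={}^t\nu+\nu$.
We treat three cases of increasing generality.

{\it Case 1.} Assume that $k=\bbC$, $B$ is connected and the family is locally complete.
By Lemma \ref{lem_const}, $\Psi$ is a morphism of vector bundles of constant rank. It is injective by Proposition \ref{prop_degree},
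so it is the inclusion of a subbundle. By Corollary \ref{cor_point}, the section $(\deg,0)$ lies in this subbundle at every closed point.
Since $B$ is reduced, there exists $\nu$ with $\Psi(\nu)=(\deg,0)$. The map $\Psi_b$ is injective, so the value of $\nu$ at $b$
is the element $\nu_b$ of Corollary \ref{cor_point}. By that corollary and Proposition \ref{prop_chern}, the equations (\ref{eqn_extra})
hold at every closed point. They are equalities between sections of vector bundles, so they hold on $B$.

{\it Case 2.} Assume that $k=\bbC$ and the family is arbitrary.
The equations (\ref{eqn_extra}) are preserved by pull-back along a morphism of bases. By Lemma \ref{lem_hilb} and {\it Case 1},
a degree operator satisfying them exists over each member of an affine open covering of $B$.
By uniqueness, these operators agree over the intersections, which are affine. They glue to a section of the sheaf
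$R^d(f^2)_*\Omega^d_{\cX^2}$, where $f^2\colon\cX^2\to B$ is the structure map. Since $B$ is affine, such a section is an element of $A^{d,d}(\cX^2)$.
For the same reason, all the required equations can be checked locally on $B$.

{\it Case 3.} Let $k\subset\bbC$ be arbitrary. Hodge cohomology commutes with extension of the ground field.
The conditions $\Psi(\nu)=(\deg,0)$ and (\ref{eqn_extra}) form a system of inhomogeneous linear equations over $k$.
By {\it Case 2} it has a solution over $\bbC$, so it has one over $k$. The theorem is proved. \qed

\subsection{Proof of Theorem \ref{thm_bundles}}\label{sec_proof2}
Choose a smooth $\bbQ$-algebra of finite type $R\subset\bbC$ over which the factors of $X$ have smooth projective models.
Let $\cX$ be the fibre product of these models. Enlarging $R$, we may assume that $E$ comes from a vector bundle $\cE$ on $\cX$.
By Theorem \ref{thm_main} and Proposition \ref{prop_degree}, the family $\cX$ has a degree operator $\nu$.

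The inclusion $R\subset\bbC$ defines a closed point $b$ of $\mathrm{Spec}(R\otimes_\bbQ\bbC)$, and $X$ is the fibre of $\cX_\bbC$ over $b$.
This inclusion is flat, so
$$
A_b(\cX_\bbC^m)=A(\cX^m)\otimes_R\bbC .
$$
Hence base change holds at $b$, and $\Psi_b$ is injective. We apply section \ref{sec_fibre} to the hyperk\"ahler metric for which
$\End(E)$ is hyperholomorphic. The injectivity of $\Psi_b$ shows that the image of $\nu$ is the element $\nu_b$ of Corollary \ref{cor_point}.
So $\Phi$ identifies the grading of $A(\cX)\otimes_R\bbC$ with that of $K(X)$.
By Proposition \ref{prop_chern}, the class of $\ch(\cE)\exp(-c_1(\cE)/r)$ in this ring has no components of degree greater than $e$.
The same is then true of its image under the graded homomorphism $A(\cX)\otimes_R\bbC\to A(X/\bbQ)$.
The last claim of the theorem follows, because $c_1(E)$ has degree zero by Proposition \ref{prop_degree}. \qed

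\end{document}
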